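\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Regularity of $W^{s,n/s}$-harmonic maps]{H\"older regularity of $W^{s,n/s}$-harmonic maps into arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
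\keywords{fractional $p$-Laplacian; fractional harmonic map; $n$-harmonic map; self-improving property}

\begin{document}
\begin{abstract}
We prove that critical points of the conformally invariant $W^{s,n/s}$-energy among maps into a smooth closed manifold are locally H\"older continuous, for all $n\ge1$ and $0<s<1$. No symmetry of the target, minimality or stationarity is assumed. The result covers the fractional $p$-Laplacian and its regional version. The argument also applies at $s=1$, where it gives the regularity of weakly $n$-harmonic maps in dimension $n$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$ be open and let $\N\subset\R^N$ be a smooth closed submanifold. We study $\N$-valued weak solutions of
\begin{equation}\label{eq:main}
\mathrm{p.v.}\int_{D}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy\ \perp\ T_{u(x)}\N\qquad\text{in }\Omega .
\end{equation}
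The choice $D=\R^n$ gives the \emph{fractional $p$-Laplacian} and $D=\Omega$ gives the \emph{regional} one. Our standing assumption is $0<s<1$ and $p=n/s$. Solutions are then the critical points of the M\"obius invariant energy $[u]^p_{W^{s,p}(D)}$, and are called \emph{$W^{s,n/s}$-harmonic maps}.

Kuusi, Mingione and Sire \cite{KMS} discovered that weak solutions of nonlocal equations gain differentiability. Schikorra \cite{Sch16} derived this from a nonlinear commutator estimate for $p\ge2$, and Lee and Song \cite{LS} reached all $p>1$. These results need a right-hand side slightly better than the dual of the energy space. In \eqref{eq:main} the right-hand side is a Lagrange multiplier of the size of the energy density, so it is merely integrable. Such growth alone allows discontinuous solutions, as Frehse \cite{Fr} showed in the local case. The question is whether the geometry of \eqref{eq:main} nevertheless forces self-improvement. This problem is one of the original applications of the commutator method \cite{Sch15,Sch16}.

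For general targets the answer has been known in the quadratic cases. It is due to H\'elein \cite{He} for $s=1$, $n=2$ (see also Rivi\`ere \cite{Ri}), and to Da Lio and Rivi\`ere \cite{DR} for $s=\frac12$, $n=1$. For $p\ne2$, regularity was proved for spheres by Schikorra \cite{Sch15}, and for homogeneous targets and for minimizers by Mazowiecka and Schikorra \cite{MS1,MS2}. Finer estimates for fractional harmonic maps are given in \cite{KNS}. The local problem for $n\ge3$ is surveyed in \cite{SS}. There the known results need a symmetric target \cite{TW} or extra regularity of the map \cite{MPS,MaS}. We are not aware of an earlier solution of either problem for all critical points and all targets.

\subsection{Fractional $p$-Laplacian}
Let $\Pi(a)$ be the orthogonal projection onto $T_a\N$ and let $J(z)=|z|^{p-2}z$.

\begin{theorem}\label{thm:1}
Let $n\ge1$, $0<s<1$, $p=n/s$, $D\in\{\Omega,\R^n\}$ and $f\in L^\infty_{\rm loc}(\Omega;\R^N)$. Let $u:D\to\N$ be measurable, with $u\in W^{s,p}_{\rm loc}(\Omega)$ and
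\[
\int_D\int_D J(u(x)-u(y))\cdot\big(\Pi(u(x))\vp(x)-\Pi(u(y))\vp(y)\big)\frac{dx\,dy}{|x-y|^{2n}}=\int_\Omega f\cdot\vp\,dx
\]
for all $\vp\in C_c^\infty(\Omega;\R^N)$. Then $u\in C^{0,\alpha}_{\rm loc}(\Omega)$ for some $\alpha=\alpha(n,s,N)>0$.
\end{theorem}

\subsection{The $n$-Laplacian}
\begin{theorem}\label{thm:2}
Let $n\ge2$ and let $u\in W^{1,n}_{\rm loc}(\Omega;\N)$ satisfy $\int|\nabla u|^{n-2}\nabla u\cdot\nabla(\Pi(u)\vp)\,dx=0$ for all $\vp\in C_c^\infty(\Omega;\R^N)$. Then $u$ is locally H\"older continuous.
\end{theorem}

The proof bounds the flux of $u$ out of a ball $B$ by the energy $\lambda(B)$. A commutator estimate shows that small flux implies decay of oscillation. A moving frame gives a flux bound $\Lambda\lambda(B)^\beta$ with $\beta>1$, up to a harmless term. We then show that \emph{this bound implies itself with $\Lambda/2$ in place of $\Lambda$}. Since $\beta>1$, the balls with a small share of the energy carry little flux in total. The other balls line up along finitely many long annuli, or necks. On a neck the map is close to a slowly moving curve, and dilation invariance conserves the modulus of the flux. Finite energy forces the flux to be small at the inner ends, hence also at the outer end.

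\begin{remark}
For $p>2$ the proof uses the invariance of the kernel and a number of derivatives of $\N$ that grows with $p$. We make no claim for the measurable kernels of \cite{KMS,LS}.
\end{remark}

Section \ref{sec:pre} fixes notation and collects tools. Section \ref{sec:first} contains the decay lemma and the first flux bound. Section \ref{sec:trunc} removes the balls of small energy, and Section \ref{sec:neck} treats the necks. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:frac} and \ref{sec:loc}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
Constants $c$, and those hidden in $\lesssim$ and $\approx$, depend on $n,s,\N$ unless stated otherwise. We write $(g)_B$ for averages and $p'=p/(p-1)$. We fix a standard mollifier $\rho$ supported in $B_1$ and put $\rho_k=2^{kn}\rho(2^k\cdot)$. A \emph{test function} is a bounded, compactly supported element of $W^{s,p}(\R^n)$. Set
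\[
\delta g=g(x)-g(y),\qquad d\nu=\frac{dx\,dy}{|x-y|^{2n}},\qquad \lambda_g(U)=\iint_{U\times\R^n}|\delta g|^p\,d\nu,
\]
\[
\cL v[\vp]=\iint J(\delta v)\cdot\delta\vp\,d\nu,\qquad \cT v[\vp]=\cL v[\Pi(v)\vp].
\]
For scalar $\chi$, $\cL v[\chi]$ is a vector in $\R^N$. Let $\pi\in C_c^\infty(\R^N;\R^N)$ agree near $\N$ with the nearest point projection, so that $D\pi=\Pi$ on $\N$. By Taylor's formula, $(1-\Pi(a))(a-b)=\mathcal A(a,b)[a-b,a-b]$ for $a,b\in\N$, with $\mathcal A$ smooth. Hence, for $\N$-valued $v$,
\begin{equation}\label{eq:LT}
\cL v[\vp]=\cT v[\vp]+2\iint\cB_v\cdot\vp(x)\,d\nu,\qquad \cB_v\coloneqq(1-\Pi(v(x)))J(\delta v),\qquad|\cB_v|\lesssim|\delta v|^p .
\end{equation}
For $p>2$ we use the standard inequalities
\begin{equation}\label{eq:J}
\begin{gathered}
(J(a)-J(b))\cdot(a-b)\approx|J(a)-J(b)||a-b|\approx(|a|+|b|)^{p-2}|a-b|^2,\\
|J(a)-J(b)-J'(b)(a-b)|\lesssim(|a|+|b|)^{p-3}|a-b|^2 .
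\end{gathered}
\end{equation}

\subsection{Morrey norms and flux}
In the regional case we extend $u$ by a point of $\N$. This changes $f$ by a locally bounded function. Write $\lambda=\lambda_u$. After rescaling a small ball around any given point, we may assume that
\begin{equation}\label{eq:small}
\lambda(B_1)\le\ep,\qquad|\cT u[\vp]|\le\ep^2\|\vp\|_{L^1}\quad\text{if }\supp\vp\subset B_1,
\end{equation}
with $\ep>0$ as small as we wish. By \eqref{eq:LT} and mollification, all test functions are allowed here.

Let $\kappa\in(0,\frac12)$ be the number chosen in Lemma \ref{lem:decay}. Put
\[
\sigma(U)=\iint_{U\times\R^n}|\delta u|^p|x-y|^{\kappa}d\nu,\qquad\|\vp\|_*^p=\iint|\delta\vp|^p|x-y|^{-\kappa(p-1)}d\nu .
\]
For a ball $B\subset B_1$ of radius $r$ define
\begin{gather*}
E(B)=(r^{-\kappa}\sigma(B))^{1/p},\qquad M(B)=\sup_{B'\subset B}E(B')+(\ep r^n)^{\frac1{p-1}},\\
F(B)=\sup\big\{\cL u[\vp]:\vp\in C_c^\infty(B;\R^N),\ r^{\kappa/p'}\|\vp\|_*\le1\big\}.
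\end{gather*}
We call $F(B)$ the \emph{flux}. H\"older's and Jensen's inequalities give
\begin{equation}\label{eq:hold}
\iint_{U\times\R^n}|\delta u|^{p-1}|\delta\vp|\,d\nu\le\sigma(U)^{1/p'}\|\vp\|_*,\qquad\fint_B|u-(u)_B|^p\lesssim\min\{E(B)^p,\lambda(B)\}.
\end{equation}
As $u$ is bounded, $E(B)^p\le K^\kappa\lambda(B)+cK^{\kappa-n}$ for all $K\ge1$. Thus $M(B)\to0$ uniformly as $\ep\to0$. For $\vp\in C_c^\infty(B_1)$, the norm $\|\vp\|_*$ controls the norms of $\vp$ in $W^{s,p}$ and $C^{0,\kappa/p'}$.

To \emph{normalize} a ball $B\subset B_1$ means to rescale it to $B_8$, keeping the values of $\lambda,E,M,F$ on corresponding balls. We then write $M=M(B_8)$ and $\lambda_0=\lambda(B_8)\le\ep$, and \eqref{eq:small} gives
\begin{equation}\label{eq:rhs}
|\cT u[\vp]|\le\ep M^{p-1}\|\vp\|_{L^1}\quad\text{if }\supp\vp\subset B_8 .
\end{equation}

\subsection{Technical results}
\begin{lemma}\label{lem:trace}
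On a normalized ball, $\sum_{k\ge0}\|g*\rho_{k+1}-g*\rho_k\|_{L^p(B_3,\sigma)}\lesssim M\lambda_g(B_4)^{1/p}$.
\end{lemma}
\begin{proof}
We have $|g*\rho_{k+1}-g*\rho_k|^p(x)\lesssim\lambda_g(B_{2^{-k}}(x))$. Integrate in $d\sigma$, and use Fubini's theorem and $\sigma(B_{2^{-k}}(y))\le2^{-k\kappa}M^p$.
\end{proof}

\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
Let $v$ be $\N$-valued and let $\eta\ge0$ be a test function with $\lambda_v(\supp\eta)<\infty$. Let $b$ be a map with $|v-b|\le\ell$ on $\{\eta>0\}$, where $\ell$ is small. If the last integral below is finite, then
\[
\int\eta^pd\lambda_v\lesssim|\cT v[\eta^p(v-b)]|+\iint\Big(|\delta\eta|^p(\ell+|\delta v|)^p+\min\{\eta(x),\eta(y)\}^p|\delta b|^p\Big)d\nu .
\]
\end{lemma}
\begin{proof}
Let $\vp=\eta^p(v-b)$ and, by symmetry, $\eta(x)\ge\eta(y)$. Then $\delta\vp=\eta(y)^p\delta(v-b)+\delta(\eta^p)(v-b)(x)$ and $\eta(x)^p\lesssim\eta(y)^p+|\delta\eta|^p$. By Young's inequality,
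\[
c^{-1}\eta(x)^p|\delta v|^p\le J(\delta v)\cdot\delta\vp+c|\delta\eta|^p(\ell+|\delta v|)^p+c\eta(y)^p|\delta b|^p .
\]
Integrate and use \eqref{eq:LT}. The term with $\cB_v$ is at most $c\ell\int\eta^pd\lambda_v$ and is absorbed.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $p\ge2$, let $\mu$ be a finite nonnegative measure and let $W$ be a ball of radius $r$. Put $\mathbf W^\mu(x)=\int_0^{2r}\mu(B_t(x))^{1/(p-1)}dt/t$. There is a function $0\le g\le4$ supported in $2W$, with $g=4$ a.e.\ on $W\cap\{\mathbf W^\mu>1\}$ and $\lambda_g(\R^n)+r^{-n}\int g^p\lesssim\mu(\R^n)$.
\end{lemma}
\begin{proof}
Scale to $r=\frac12$. By the weak type estimate for Wolff potentials \cite[Proposition 6.3.12]{AH}, the Bessel capacity $C_{s,p}(\{\mathbf W^\mu>1\})$ is at most $c\mu(\R^n)$. Take an almost optimal Bessel potential, truncate it and multiply by a cut-off. Since $p\ge2$, the Bessel potential space $H^{s,p}$ embeds in $W^{s,p}$.
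\end{proof}

\section{Decay and a first flux bound}\label{sec:first}
The first lemma is the commutator argument of \cite{Sch15,Sch16}. We estimate the commutator by Schwarz's lemma, as in \cite{RW,IS}.

\begin{lemma}\label{lem:decay}
There are $\kappa>0$, $\tau_1<1$ and $c$, depending on $n,s,N$, such that $E(\frac14B)\le\tau_1E(B)+cF(B)^{1/(p-1)}$.
\end{lemma}
\begin{proof}
Scale to $B=B_4$. Constants in this proof are independent of small $\kappa$. Let $U=B_4\setminus B_1$, take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$, and set $v=\eta(u-(u)_U)$. Let $\|\cdot\|$ be the norm of $L^p(|x-y|^\kappa d\nu)$ and $t=s-\kappa/p$, so that $\|\delta v\|\approx\|v\|_{W^{t,p}}$.

For complex $|z|\le\frac14\min\{s,1-s\}$, the operators $(1-\Delta)^{-z/2}:W^{t,p}\to W^{t+{\rm Re}\,z,p}$ are uniformly bounded. So $G_z=|x-y|^{-z}\delta\big((1-\Delta)^{-z/2}v\big)$ is analytic in $z$, with $\|G_z\|\lesssim\|\delta v\|$. Hence $\|G_\kappa-G_0\|\lesssim\kappa\|\delta v\|$. For $\vp=(1-\Delta)^{-\kappa/2}v$ and small $\kappa$ we get
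\[
\cL v[\vp]=\iint J(\delta v)\cdot G_\kappa|x-y|^\kappa d\nu\ge\tfrac12\|\delta v\|^p,\qquad\|\vp\|_*+\|\eta\vp\|_*\lesssim\|\delta v\| .
\]

Jensen's inequality gives $\int|u-(u)_U|^p(1+|y|)^{\kappa-2n}dy\lesssim\sigma(U)$. Let $X$ be the set of pairs that have a point in $B_2$ and do not lie in $B_1\times B_1$. Such a pair has a point in $U$, or joins $B_1$ to $\R^n\setminus B_4$. Therefore $\|1_X\delta u\|^p+\|1_X\delta v\|^p\lesssim\sigma(U)$. The integrands of $\cL v[\vp]$ and $\cL u[\eta\vp]$ agree outside $X$, so $\|\delta v\|^{p-1}\lesssim F(B_4)+\sigma(U)^{1/p'}$. It follows that
\[
\sigma(B_1)\le c_1\sigma(U)+cF(B_4)^{p'} .
\]
Add $c_1\sigma(B_1)$ to both sides and choose $\kappa$ with $4^\kappa c_1<c_1+1$.
\end{proof}

Put $\beta=\frac{p-1}{p-2}$ if $p>2$, and $\beta=2$ otherwise. For $\Lambda\ge0$ and a small $\tau_0=\tau_0(n,s,N)\le\frac12$, consider the statement
\begin{equation}\tag{$H_\Lambda$}
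F(\tfrac18B)\le\Lambda\lambda(B)^\beta+\tau_0M(B)^{p-1}\qquad\text{for all balls }B\subset B_1 .
\end{equation}
If $B'\subset\frac1{32}B$, then $32B'\subset B$. Apply Lemma \ref{lem:decay} to $4B'$ and take the supremum over $B'$. Fixing $\tau_0$ small enough, we see that $(H_\Lambda)$ implies
\begin{equation}\label{eq:D}
M(\tfrac1{32}B)\le\tau_2M(B)+c\big(\Lambda\lambda(B)^\beta\big)^{\frac1{p-1}},\qquad\tau_2=\tau_2(n,s,N)<1 .
\end{equation}

The frame in the next proof plays the role of H\'elein's \cite{He}. It is built scale by scale, like Tao's gauge for wave maps \cite{Tao}.

\begin{lemma}[First flux bound]\label{lem:frame}
For small $\ep$, $(H_{\Lambda_0})$ holds with $\Lambda_0=\Lambda_0(n,s,\N)$. If $p\le2$, one can take $\Lambda_0=0$.
\end{lemma}
\begin{proof}
Normalize $B$. It suffices to prove
\begin{equation}\label{eq:first}
F(B_1)\lesssim M\lambda_0+\ep^{1/(pp')}M^{p-1}.
\end{equation}
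Indeed, we then use Young's inequality if $p>2$, and $M\lambda_0\le\ep M^{p-1}$ if $p\le2$.

On $B_2$ let $u_0=\pi((u)_{B_3})$ and $u_k=\pi(u*\rho_k)$ for $k\ge1$. These maps are $\N$-valued by \eqref{eq:hold}. Put $d_k=|u_{k+1}-u_k|$ and $S=\sum_kd_k$. Then $d_k+2^{-k}|\nabla u_k|\lesssim M$, and $\int_{B_2}S\,d\sigma\lesssim M^p\ep^{1/p}$ by Lemma \ref{lem:trace}. Define
\[
\Theta(x,y)=\sum_{k\ge0}(d_k(x)+d_k(y))(|\delta u_k|+|\delta u_{k+1}|).
\]
We claim that
\begin{equation}\label{eq:Theta}
\|\Theta\|_{L^p(B_2\times B_2,\nu)}\lesssim M\lambda_0^{1/p}.
\end{equation}
Let $b_0^p=\lambda_0$ and $b_k^p=2^{2kn}\iint_{x\in B_4,\,|x-y|\le2^{-k}}|\delta u|^p\,dx\,dy$. Then $\sum b_k^p\lesssim\lambda_0$, and $d_k$, $2^{-k}\nabla u_k$ and $2^{-k}\nabla u_{k+1}$ have $L^p(B_2)$ norms $\lesssim2^{-ks}b_k$. Fix $x-y$ with $|x-y|\approx2^{-l}$. The $L^p(dx)$ norm of the $k$th term of $\Theta$ is $\lesssim M2^{k-l}2^{-ks}b_k$ if $k\le l$. If $k>l$, then $|\delta u_k|\lesssim(k-l)M$, and the norm is $\lesssim M(k-l)2^{-ks}b_k$. Multiply by $2^{ls}$ and apply Young's convolution inequality in $\ell^p$ to get \eqref{eq:Theta}.

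Let $Q_k=\Pi(u_k)\cdots\Pi(u_0)$. Since $|Q_{k+1}-Q_k|\lesssim d_k$, the limit $Q$ exists a.e. It satisfies $|Q|\le1$, $\Pi(u)Q=Q$ and $|Q-\Pi(u)|\lesssim S$. Write $P,P'$ for $\Pi(u_k),\Pi(u_{k+1})$ at $x$, and $R,R'$ for the same matrices at $y$. Then
\[
P'\delta Q_{k+1}=P'P\,\delta Q_k+\big[(P'-R')(1-R')(R-R')-(P'-P)(1-P)(R-P)\big]Q_k(y).
\]
Since $\delta Q_0=0$, this gives
\begin{equation}\label{eq:Qk}
|\Pi(u_k(x))\delta Q_k|\lesssim\sum_{j<k}(d_j(x)+d_j(y))(|\delta u_j|+|\delta u_{j+1}|),\qquad|(1-\Pi(u_k(x)))\delta Q_k|\lesssim|\delta u_k| .
\end{equation}
Telescoping also gives $|\delta u|^2\le\Theta$. Hence $Q\in W^{s,p}(B_2)$, and $|J(\delta u)\cdot(\delta Q)\xi|\lesssim|\delta u|^{p-1}\Theta|\xi|$ for $\xi\in\R^N$.

Let $\vp\in C_c^\infty(B_1)$ with $\|\vp\|_*\le1$. As $Q\vp$ is tangent, $|\cL u[Q\vp]|\lesssim\ep M^{p-1}$ by \eqref{eq:rhs}. For $x\in B_2$ we have $\delta((1-Q)\vp)=(1-Q(x))\delta\vp-(\delta Q)\vp(y)$, where the last term vanishes unless $y\in B_1$. Thus
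\[
|\cL u[(1-Q)\vp]|\lesssim\iint_{B_2\times B_2}|\delta u|^{p-1}\Theta\,d\nu+\iint_{B_2\times\R^n}|\delta u|^{p-1}\big(\min\{S(x),1\}+|\delta u|\big)|\delta\vp|\,d\nu .
\]
The first term is $\lesssim M\lambda_0$. The term with $S$ is at most $(\int_{B_2}S\,d\sigma)^{1/p'}$. The last one is $\lesssim\sigma(B_2)^{1/p'}\lambda_0^{1/p}$, because $|\delta\vp|\lesssim|x-y|^{\kappa/p'}$. This proves \eqref{eq:first}.
\end{proof}

\section{Approximation by truncated maps}\label{sec:trunc}
In this section and the next, $p>2$. Assume $(H_\Lambda)$ with $\Lambda\le\Lambda_0$, normalize a ball with $\lambda_0>0$, and define $\om>0$ by
\begin{equation}\label{eq:omega}
\om^{p-1}=\Lambda\lambda_0^\beta+M^{p-1}.
\end{equation}
Then $\om\to0$ uniformly as $\ep\to0$.

\begin{proposition}\label{prop:trunc}
Let $\ep\le\theta\le1$, with $\ep$ small. There are a set $P$ of at most $\theta^{2-p}$ points, a map $v:\R^n\to\N$ and a measure $\m\ge0$ with $\m(B_2)\lesssim\theta$ having the following properties. Here
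\[
d=\min\{1,\dist(\cdot,P)\},\qquad\varrho(x,y)=\min\Big\{1,\frac{|x-y|}{\max\{d(x),d(y)\}}\Big\},
\]
and the constants do not depend on $\theta$.
\begin{enumerate}
\item $\lambda_v(B_2)\le1$, and $\lambda_v(B_{d(x)/4}(x))\lesssim\om^p$ for $x\in B_{3/2}\setminus P$. For a.e.\ $x,y\in B_2$ we have $|\delta v|\lesssim\om\log(2+|x-y|/\min\{d(x),d(y)\})$.
\item If $\vp$ is a test function supported in $B_2$ with $|\vp|\le1$ and $|\delta\vp|\le\varrho+|\delta v|/\om+R(x,y)$, then $|\cT v[\vp]|\lesssim\om^{p-1}\big(\m(\supp\vp)+\theta^{1/p'}\|R\|_{L^p(\nu)}\big)$.
\item $|\cL u[\vp]-\cL v[\vp]|\lesssim\theta^{1/p'}\om^{p-1}\|\vp\|_*$ for $\vp\in C_c^\infty(B_1)$.
\item $|\cL v[\chi]|\lesssim\iint|\delta u|^{p-1}|\delta\chi|\,d\nu+\om^{p-1}\m(\supp\chi)$ for $\chi\in C_c^\infty(B_2)$ with $|\delta\chi|\le\varrho$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: the set $P$.} Call a ball in $B_8$ \emph{heavy} if its $\lambda$-measure exceeds $\theta^{p-2}\lambda_0$. The radii of heavy balls are bounded below. Select disjoint heavy balls successively, each with radius at most twice the infimum of the radii still available. This stops after at most $\theta^{2-p}$ steps. Let $P$ be the set of centers. Every heavy $B_r(x)$ meets a selected ball of radius at most $2r$. Hence $B_{d(x)/3}(x)$ is not heavy for $x\in B_5\setminus P$. Since $(p-2)(\beta-1)=1$,
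\begin{equation}\label{eq:light}
\Lambda\lambda(B')^\beta\le\om^{p-1}\theta\lambda(B')/\lambda_0\qquad\text{if $B'$ is not heavy.}
\end{equation}

On $B_5\setminus P$ put $\bar u(x)=\int u(x+d(x)z)\rho(z)\,dz$. By \eqref{eq:hold}, the $L^p$ mean oscillation of $u$ on balls in $B_8$ is $\lesssim\om$. Therefore $|\delta\bar u|\lesssim\om\log(1+|x-y|/\min\{d(x),d(y)\})$, and
\begin{equation}\label{eq:ubar}
\int_{B_5}\frac{|\delta\bar u|^p}{|x-y|^{2n}}\,dy+\int_{\R^n}\frac{|u(y)-\bar u(x)|^p}{(1+|y|)^{2n}}\,dy\lesssim\frac{\om^p}{d(x)^n}.
\end{equation}
For the first integral, use $|\nabla\bar u|\lesssim\om/d$ when $|x-y|\le d(x)/2$. Where $|x-y|\approx2^jd(x)$ with $j\ge0$, the maximal theorem bounds the $L^p$ average of $|\delta\bar u|$ by $c(1+j)\om$. For the second integral, compare both terms with $(u)_{B_8}$ and use $\sigma(B_8)\lesssim\om^p$.

\textbf{Step 2: the bad set.} Cover $B_5\setminus P$ by balls $W_i=B_{d(x_i)/10}(x_i)$, $x_i\in B_5$, whose doubles have bounded overlap. Let $\mu_i$ be the restriction of $\theta\lambda/\lambda_0$ to $2W_i$. Iterate \eqref{eq:D} at $x\in W_i$, starting from the radius of $W_i$, and sum over the scales using \eqref{eq:light}. This gives
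\[
\sup_{r<d(x)}|(u)_{B_r(x)}-\bar u(x)|\le c_1\om\big(1+\mathbf W^{\mu_i}(x)\big).
\]
Let $O\subset B_5\setminus P$ be the open set where the left side exceeds $2c_1\om$. Then $|u-\bar u|\lesssim\om$ a.e.\ in $B_5\setminus O$. Let $g$ be the sum of the functions that Lemma \ref{lem:cap} assigns to $(\mu_i,W_i)$. By bounded overlap,
\begin{equation}\label{eq:g}
g\ge4\ \text{ a.e.\ on }O,\qquad\lambda_g(\R^n)+\int g^pd^{-n}dx\lesssim\theta .
\end{equation}

For $y\in O\cap B_4$ let $r_y=\min\{1,\dist(y,\R^n\setminus O)\}$. Then $\fint_{B_{r_y/2}(y)}|u-\bar u|^p\lesssim\om^p$. This is clear if $r_y\ge d(y)/10$. Otherwise compare with the ball of radius $r_y$ about a nearest point outside $O$. Vitali's covering lemma now gives
\[
\int_{O\cap B_4}\frac{|u-\bar u|^p(y)}{|x-y|^{2n}}\,dy\lesssim\om^p\int_O\frac{dy}{|x-y|^{2n}}\qquad(x\notin O).
\]
For $x\in B_4\setminus O$ and $y\in O$ we have $(4-g(x))_+\le|\delta g|$ and $|\delta u|\lesssim\om+|\delta\bar u|+|u-\bar u|(y)$. So \eqref{eq:ubar} and \eqref{eq:g} yield
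\begin{equation}\label{eq:jump}
\iint_{B_4\times(O\cap B_4)}(4-g(x))_+^p|\delta u|^p\,d\nu\lesssim\theta\om^p .
\end{equation}

Let $\eta=\eta_0\min\{g,1,(4-g)_+\}$, where $\eta_0\in C_c^\infty(B_3)$ is a cut-off equal to $1$ on $B_{5/2}$. Apply Lemma \ref{lem:cacc} to $u$ with $b=\bar u$ and $\ell\approx\om$. To bound $\iint|\delta\eta|^p|\delta u|^pd\nu$, assume $\eta(x)>\eta(y)$. Use \eqref{eq:jump} for $y\in O\cap B_4$, use $|\delta u|\lesssim\om+|\delta\bar u|$ for $y\in B_4\setminus O$, and use \eqref{eq:ubar} for $y\notin B_4$. The other terms are controlled by \eqref{eq:rhs}, \eqref{eq:ubar} and \eqref{eq:g}. We obtain
\begin{equation}\label{eq:shell}
\lambda\big(B_{5/2}\cap\{1\le g\le3\}\big)\lesssim\theta\om^p .
\end{equation}

\textbf{Step 3: the map $v$.} Define
\[
v=\pi\big(\bar u+\min\{1,(3-g)_+\}(u-\bar u)\big)\ \text{ in }B_{5/2},\qquad v=u\ \text{ elsewhere}.
\]
Then $v=u$ where $g\le2$, and $|v-\bar u|\lesssim\om$ in $B_{5/2}$. Let $Z=B_{5/2}\cap\{g>1\}$ and $Y=B_{5/2}\cap\{g\le3\}$. Let $\cZ$ be the set of pairs $(x,y)$ such that $\{x,y\}$ meets both $B_2$ and $Z$. Put
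\[
G=|\delta v|+\om|\delta g|+\om\varrho+|\delta u|1_{\{x\in Y\text{ or }y\in Y\}} .
\]
We claim that $\iint_{\cZ}G^pd\nu\lesssim\theta\om^p$. The terms with $\delta g$ and $\varrho$ are covered by \eqref{eq:g}.

For the last term let $x\in Y$. If $1\le g\le3$ at a point of $\{x,y\}\cap B_{5/2}$, use \eqref{eq:shell}. Otherwise $g(x)<1$, $y\in Z$ and $g(y)>3$. Then use \eqref{eq:jump} if $y\in O$, and $|\delta u|\lesssim\om|\delta g|+|\delta\bar u|$ if $y\notin O$.

For the first term, $|\delta v|\lesssim|\delta\bar u|+\om|\delta g|+|\delta u|1_{Y\times Y}$ on $B_{5/2}\times B_{5/2}$. Pairs leaving $B_{5/2}$ are covered by \eqref{eq:ubar}. This proves the claim. Set
\[
\m(U)=\om^{-p}\iint_{\cZ\cap(U\times\R^n)}G^p\,d\nu+\ep|U| .
\]

\textbf{Step 4: the four properties.} Let $\zeta=\min\{1,(2-g)_+\}$, so that $\Pi(u)\zeta=\Pi(v)\zeta$. For $\vp$ as in (2), the integrands of $\cT v[\vp]$ and $\cT u[\zeta\vp]$ agree outside $\cZ$. On $\cZ$ both are $\lesssim G^{p-1}(G/\om+R)$. With \eqref{eq:rhs} this proves (2).

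Similarly, (4) follows from $|\delta v|^{p-1}\varrho\le G^p/\om$. Lemma \ref{lem:trace} and \eqref{eq:g} give $\sigma(Z)\le\int_{B_3}g^pd\sigma\lesssim\theta\om^p$. So (3) follows from \eqref{eq:hold} and H\"older's inequality on $\cZ$.

In (1), $\lambda_v(B_2)\le\ep+c\theta\om^p$, and the pointwise bound is inherited from $\bar u$. For the local energy bound apply Lemma \ref{lem:cacc} to $v$, with the constant $b=\bar u(x)$ and a cut-off supported in $B_{d(x)/3}(x)$. Then use (2) and \eqref{eq:ubar}.
\end{proof}

\section{Conservation of flux along necks}\label{sec:neck}
Fix a center $x_0$ and write $x=x_0+e^{-t}\vartheta$, $y=x_0+e^{-t'}\vartheta'$ with $\vartheta,\vartheta'\in\mathbb S^{n-1}$, and $h=t-t'$. Then
\[
d\nu=(2\cosh h-2\vartheta\cdot\vartheta')^{-n}\,dt\,d\vartheta\,dt'\,d\vartheta' .
\]
Integrating the kernel in $\vartheta'$ gives an even function $k(h)\lesssim(1+|h|^{-n-1})e^{-|h|}$. As $p>n$, the number $c_*=|\mathbb S^{n-1}|\int|h|^pk(h)\,dh$ is finite. We identify an interval of values of $t$ with the slab over it, and integrate over slabs in $dt\,d\vartheta$.

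Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Put
\[
\chi_{t_0}=\chi(t-t_0),\qquad\Phi(t_0)=\cL v[\chi_{t_0}],\qquad T=\lceil(\log\om)^2\rceil,\qquad I=[a-10T,b+10T].
\]
In this section $v$ is any $\N$-valued map such that, for a constant $c_0$ and a measure $\m$:
\begin{enumerate}
\item[(N1)] $\lambda_v(I)\le1$, and $\lambda_v(S)\le c_0\om^p$ and $\osc_Sv\le c_0\om$ for each unit slab $S\subset I$;
\item[(N2)] $|\cT v[\vp]|\le c_0\om^{p-1}\m(\supp\vp)$ for test functions supported in $I$ with $|\vp|\le1$ and $|\delta\vp|\le|h|+|\delta v|/\om$.
\end{enumerate}

\begin{proposition}\label{prop:neck}
Let $\tau>0$, and let $\om$ and $\m(I)$ be small in terms of $\tau$ and $c_0$. If $|\Phi|\ge\tau\om^{p-1}$ on $[a,b]$, then
\[
b-a\le c_\tau\om^{-p},\qquad\big||\Phi(a)|-|\Phi(b)|\big|\le c_\tau\om^{p-1}\big(\m(I)+T^{-1/2}\big).
\]
\end{proposition}

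Comparison with a radial map and the use of dilations on annuli are classical for smooth harmonic maps \cite{SU}. Here $v$ is not known to be stationary, so we apply the dilation identity to a smooth curve near $v$. The neck can have length $\om^{-p}$, so this curve must be accurate to high order in $\om$.

For the rest of the section we assume the hypotheses of the proposition, and constants may depend on $\tau$ and $c_0$. A quantity is \emph{negligible} if it is $O(\om^j)$ for every $j$, as $e^{-T/c}$ is.

\subsection{Reductions}
Put $A=|\delta v|+\om|h|$. By (N1) and H\"older's inequality, for unit slabs $S\subset I$,
\begin{equation}\label{eq:E}
\iint_{x\in S}A^{p-j}|h|^je^{|h|/(2p)}d\nu\lesssim\om^{p-j}\qquad(1\le j\le p).
\end{equation}
Let $t_0,t_1\in[a-9T,b+9T]$. H\"older's inequality also gives $|\Phi(t_0)|^{p'}\lesssim\int_Ie^{-|t-t_0|/(2p)}d\lambda_v$, up to a negligible term. So $|\Phi|\lesssim\om^{p-1}$, and integration in $t_0$ gives $b-a\lesssim\om^{-p}$. Testing \eqref{eq:LT} with $\chi_{t_0}-\chi_{t_1}$ gives
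\begin{equation}\label{eq:short}
|\Phi(t_0)-\Phi(t_1)|\lesssim\om^{p-1}\big(\m(I)+\om(1+|t_0-t_1|)\big).
\end{equation}
Hence $|\Phi|\approx\om^{p-1}$ on $[a-9T,b+9T]$.

From now on we delete from $\nu$ the pairs with $|h|>T$, and add $\om^{p+2}dt\,d\vartheta$ to $\m$ on $I$. Then (N1) and (N2) persist, $\Phi$ changes negligibly, and $\m(I)$ grows by $O(\om^2)$. Fix an integer $j_0\ge2p+2$.

Let $\gamma=\gamma(t)$ be a smooth curve such that the averages of $\gamma'$ over intervals of length at most $T$ stay away from $0$. Pairing $h$ with $-h$ gives $\cL\gamma[\vp]=\int\cR\gamma\cdot\vp$, where
\begin{equation}\label{eq:R}
\cR\gamma(t)=-\int_{|h|\le T}U_\gamma(t,h)|h|^pk(h)\,dh,\qquad U_\gamma(t,h)=\frac1h\Big[J\Big(\fint_t^{t+h}\gamma'\Big)-J\Big(\fint_{t-h}^t\gamma'\Big)\Big].
\end{equation}
The function $U_\gamma$ is smooth, and $U_\gamma(t,0)=(J(\gamma'))'$.

\subsection{Comparison with approximate solutions}
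\begin{lemma}\label{lem:formal}
For $q\in\N$ and $\xi\in T_q\N$ with $|\xi|\approx1$ there is a smooth curve $\Gamma:[-2T,2T]\to\N$, depending continuously on $(q,\xi)$ in $C^1$, such that
\[
\Gamma(0)=q,\quad\Gamma'(0)=\om\xi,\quad|\Gamma^{(j)}|\le c_j\om^j\ \ (j\ge1),\quad\|\Pi(\Gamma)\cR\Gamma\|_{C^1([-T,T])}\lesssim\om^{j_0}.
\]
\end{lemma}
\begin{proof}
Write $\Gamma(t)=X(\om t)$, so that $U_\Gamma(t,h)=\om^pU_X(\om t,\om h)$. Taylor expansion in $\om h$ gives
\[
\om^{-p}\cR\Gamma=-\frac{c_*}{|\mathbb S^{n-1}|}(J(X'))'+\sum_{j=1}^{j_0}\om^jR_j[X]+O(\om^{j_0})\quad\text{in }C^1,
\]
where $R_j[X]$ is a smooth function of finitely many derivatives of $X$, as long as $X'\ne0$.

Take $X=\pi(X_0+\om X_1+\dots+\om^{j_0}X_{j_0})$. Here $X_0$ is the geodesic with data $(q,\xi)$, and the $X_j$ are tangent fields along $X_0$ with zero Cauchy data. Expand $\om^{-p}\Pi(X_0)\Pi(X)\cR\Gamma$ in powers of $\om$. The constant term vanishes. The vanishing of the $j$th coefficient is a linear second order system for $X_j$, with source determined by $X_0,\dots,X_{j-1}$. Its leading coefficient is a nonzero multiple of $J'(X_0')$, which is positive definite. Solve these systems successively on $[-1,1]$. Finally, $\Pi(X_0)$ is uniformly injective on $T_X\N$.
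\end{proof}

\begin{lemma}[Excess estimate]\label{lem:excess}
There is a constant $L\ge8p$ with the following property. Put $m(t_0)=\int_Ie^{-|t-t_0|/(2L)}d\m$. For each $t_0\in[a-5T,b+5T]$ there is a curve $\Gamma$ from Lemma \ref{lem:formal}, translated to $t_0$, such that $|\Phi(t_0)-c_*J(\Gamma'(t_0))|\lesssim\om^pT$ and
\[
\cE\coloneqq\iint_{\Sigma\times\Sigma}\eta(t)A^{p-2}|\delta w|^2d\nu+\om^{p-2}\int_\Sigma\eta|w|^2\lesssim\om^pm(t_0).
\]
Here $w=v-\Gamma$, $\eta=e^{-|t-t_0|/L}$ and $\Sigma=[t_0-T,t_0+T]$.
\end{lemma}
\begin{proof}
Take $t_0=0$. Since $m(0)\gtrsim\om^{p+2}$, negligible errors may be ignored. In particular all double integrals below can be restricted to $\Sigma\times\Sigma$, by \eqref{eq:E} and the decay of $\eta$ and $k$. Let $\cE_1$ be the first term of $\cE$. Let $\bar w(t)$ be the step function formed by the means of $w$ over the slabs $[j,j+1)$, and let $V=J(\delta v)-J(\delta\Gamma)$.

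\textbf{Step 1: choice of $\Gamma$.} Let $q_0=\pi((v)_{[0,1)})$ and $\Pi_0=\Pi(q_0)$. A chord $z$ of $\N$ with endpoints within $c\om T$ of $q_0$ satisfies $|(1-\Pi_0)z|\lesssim\om T|z|$. Hence $|(1-\Pi_0)\Phi(0)|\lesssim\om^pT$. We choose $\Gamma$ so that
\begin{equation}\label{eq:match}
\Pi_0\bar w(0)=0,\qquad\Pi_0\iint V\,\delta\chi\,d\nu=0 .
\end{equation}
To do so, use the data $q=\pi(q_0+\om\xi_0)$ and $\xi=\Pi(q)\xi_1$, with $\xi_0,\xi_1\in T_{q_0}\N$. Uniformly for $|\xi_0|\lesssim1$ and $|\xi_1|\approx1$, as $\om\to0$,
\[
\Big(-\om^{-1}\Pi_0\bar w(0),\ \om^{1-p}\Pi_0\iint J(\delta\Gamma)\delta\chi\,d\nu\Big)=\big(\xi_0+\tfrac12\xi_1,\ c_*J(\xi_1)\big)+o(1).
\]
The map on the right is a homeomorphism, and $|\Pi_0\Phi(0)|\approx\om^{p-1}$. So Brouwer's theorem gives \eqref{eq:match}. The asserted bound on $\Phi(0)-c_*J(\Gamma'(0))$ follows from \eqref{eq:match} and $|\Gamma''|\lesssim\om^2$.

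On $\Sigma$ we have $|\delta\Gamma|\approx\om|h|$, $A\approx\om|h|+|\delta w|$ and $|w|\lesssim\om(1+|t|)$. By \eqref{eq:J}, $V\cdot\delta w\approx|V||\delta w|\approx A^{p-2}|\delta w|^2$.

\textbf{Step 2: Poincar\'e inequalities.} If $1\le|h|\le6$, then $A\ge\om$ and the kernel is bounded below. Let $S\subset\Sigma$ be a slab of length $2$, and let $S'$ be its $6$-neighborhood in $\Sigma$. Comparing with a unit slab at distance $1$ from $S$, we find
\begin{equation}\label{eq:poinc}
\om^{p-2}\int_S|w-(w)_S|^2\lesssim\iint_{S'\times S'}A^{p-2}|\delta w|^2d\nu .
\end{equation}
Summing along chains of slabs and using Young's convolution inequality gives $\cE\le c_L(\cE_1+\om^{p-2}|\bar w(0)|^2)$. By \eqref{eq:match} and the chord estimate, $|\bar w(0)|^2\lesssim\om^2T^2\int\eta|w|^2$. Therefore
\begin{equation}\label{eq:EE}
\cE\le c_L\cE_1 .
\end{equation}
Moreover $A^p\lesssim\om^p|h|^p+|\delta w|^p$. So if $0\le z\le c_L\om T$ and $\int\eta z^2\le c_L\int\eta|w|^2$, then
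\begin{equation}\label{eq:z}
\iint\eta(t)A^pz(x)^2d\nu\le c_L\om^2T^2\cE .
\end{equation}

\textbf{Step 3: the test function.} Put $\xi_*=\int_{-T}^T\eta'\bar w\,dt$ and
\[
\Psi(t)=\xi_*\chi(t)-\int_{-T}^t\eta'\bar w,\qquad\vp=(\eta-e^{-T/L})w+\Psi\ \text{ on }\Sigma,\qquad\vp=0\ \text{ elsewhere}.
\]
Since $|\Psi(t)|\lesssim\int_{|t_1|\ge|t|-1}\eta|\bar w|\,dt_1$, the function $z=|w|+|\Psi|/\eta$ is admissible in \eqref{eq:z}. Also $z\le c_L\om(1+|t|)$ and $|\xi_*|^2\le c_L\om^{2-p}\cE$. By \eqref{eq:LT},
\[
\iint V\cdot\delta\vp\,d\nu=\cT v[\vp]-\cT\Gamma[\vp]+2\iint(\cB_v-\cB_\Gamma)\cdot\vp(x)\,d\nu .
\]
A partition of unity in $t$ and (N2) give $|\cT v[\vp]|\le c_L\om^pm(0)$. Lemma \ref{lem:formal} gives the same bound for $\cT\Gamma[\vp]$. The formula for $\cB$ in terms of $\mathcal A$ gives
\begin{equation}\label{eq:BB}
|\cB_v-\cB_\Gamma|\lesssim A^{p-1}|\delta w|+A^p|w(x)| .
\end{equation}
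With the Cauchy--Schwarz inequality and \eqref{eq:z} we conclude that
\begin{equation}\label{eq:upper}
\iint V\cdot\delta\vp\,d\nu\le c_L\om^pm(0)+c_L\om T\cE .
\end{equation}

\textbf{Step 4: coercivity.} Up to the negligible term $e^{-T/L}\delta w$,
\[
\delta\vp=\eta(t')\delta w+R+\xi_*\delta\chi,\qquad R=\int_{t'}^t\eta'(t_1)\big(w(x)-\bar w(t_1)\big)dt_1 .
\]
The first term contributes at least $\cE_1/c$ to the left side of \eqref{eq:upper}.

For the second, let $Y$ be the supremum of $|w(x)-\bar w(t_1)|$ over $t_1$ between $t$ and $t'$. Then $Y\lesssim\om(1+|h|)$ and $|R|\le L^{-1}\eta(t)|h|e^{|h|/L}Y$. By Young's inequality,
\[
A^{p-2}h^2e^{2|h|/L}Y^2\lesssim|\delta w|^p+\om^{p-2}|h|^pe^{|h|/4}Y^2 .
\]
By \eqref{eq:poinc} and the decay of $k$, the integral of the right side against $\eta(t)d\nu$ is $\lesssim\cE_1$, uniformly in $L\ge8p$. Hence $\iint|V||R|\,d\nu\le c\,\cE_1/L$. We fix $L$ so large that this is absorbed.

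For the third term, only $(1-\Pi_0)V$ matters, by \eqref{eq:match}. Write $(1-\Pi_0)J(\delta v)=\cB_v+(\Pi(v(x))-\Pi_0)J(\delta v)$, and likewise for $\Gamma$. Then \eqref{eq:BB} and $A\lesssim\om T$ give
\[
|(1-\Pi_0)V|\lesssim\om TA^{p-2}|\delta w|+A^{p-1}|w(x)| .
\]
Since $\delta\chi\ne0$ forces $|h|\ge|t|-1$, \eqref{eq:E} gives $\iint A^{p-2}|\delta\chi|^2\eta(t)^{-1}d\nu\lesssim\om^{p-2}$. By the Cauchy--Schwarz inequality and \eqref{eq:z}, the third term contributes $O(\om T\cE)$.

Thus $\cE_1\lesssim\om^pm(0)+\om T\cE$, and \eqref{eq:EE} finishes the proof.
\end{proof}

\subsection{The conservation law}
\begin{proof}[Proof of Proposition \ref{prop:neck}]
\textbf{Step 1: a single smooth curve.} Take $\zeta\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,j_0$. Let $\hat v(t)$ be the spherical mean of $v$, and set
\[
\gamma=\pi(\zeta*\hat v),\qquad w=v-\gamma .
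\]
By (N1), $|w|\lesssim\om$ and $|\gamma^{(j)}|\lesssim\om$ for $1\le j\le3$. Let $t_0$ and $\Gamma$ be as in Lemma \ref{lem:excess}. Since $\zeta*\Gamma=\Gamma+O(\om^{j_0})$ in $C^3$, that lemma gives
\begin{equation}\label{eq:gG}
|(\gamma-\Gamma)^{(j)}(t)|\lesssim\om\,e^{|t-t_0|/(2L)}m(t_0)^{1/2}\qquad(0\le j\le3,\ |t-t_0|\le T-1).
\end{equation}
Taking $t=t_0$, we obtain on $[a-5T,b+5T]$
\begin{equation}\label{eq:slope}
|\gamma'|\approx\om,\qquad|\gamma''|\lesssim\om(m^{1/2}+\om),\qquad|\Phi-c_*J(\gamma')|\lesssim\om^{p-1}(m^{1/2}+\om T).
\end{equation}
By \eqref{eq:short}, $\gamma'/\om$ is therefore nearly constant on intervals of length $2T$. So $|\delta\gamma|\approx\om|h|$ for $|h|\le T$, and \eqref{eq:R} applies.

Put $r=\Pi(\gamma)\cR\gamma$. Insert \eqref{eq:gG} into \eqref{eq:R}, noting that $|h|\ge T/2$ contributes negligibly. With Lemma \ref{lem:formal} we get, on $[a-3T,b+3T]$,
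\begin{equation}\label{eq:res}
|\cR\gamma|+|(\cR\gamma)'|\lesssim\om^{p-1},\qquad|r'|\lesssim\om^{p-1}m^{1/2}.
\end{equation}
For $S=[t_0,t_0+1]$ in the same range, Lemma \ref{lem:excess}, \eqref{eq:gG} and \eqref{eq:E} give
\begin{equation}\label{eq:w}
\iint_{x\in S}A^{p-2}\big(|\delta w|^2+h^2|w(x)|^2\big)d\nu+\om^{p-2}\int_S|w|^2\lesssim\om^pm(t_0).
\end{equation}
Here we also used $A^{p-2}h^2|w|^2\lesssim|\delta w|^p+\om^{p-2}|h|^p|w|^2$. Let $K$ be the $2T$-neighborhood of $\{a,b\}$. Then
\begin{equation}\label{eq:m}
\int m\,dt\lesssim\m(I),\qquad\frac1T\int_Km^{1/2}dt\lesssim T^{-1/2}.
\end{equation}
Below, $\simeq$ means equality up to $O\big(\om^p(\m(I)+T^{-1/2})\big)$.

\textbf{Step 2: testing with $\gamma'$.} Let $\psi(t)=(1-\dist(t,[a,b])/T)_+$ and $z=(\Pi(v)-\Pi(\gamma))\gamma'$. By (N2),
\begin{equation}\label{eq:test}
\cL v[\psi\gamma']+\cL v[\psi z]=\cT v[\psi\gamma']\simeq0 .
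\end{equation}
Since $|\delta(\psi\gamma')|\lesssim\om|h|$, we deduce from \eqref{eq:J} and \eqref{eq:w} that
\[
\cL v[\psi\gamma']\simeq\cL\gamma[\psi\gamma']+\iint J'(\delta\gamma)\delta w\cdot\delta(\psi\gamma')\,d\nu .
\]
The matrix $J'$ is symmetric. So the last integrand differs from $J'(\delta\gamma)\delta\gamma'\cdot\delta(\psi w)$ by
\[
\delta\psi\,\big(J'(\delta\gamma)\delta w\cdot\gamma'(t)-J'(\delta\gamma)\delta\gamma'\cdot w(x)\big).
\]
As $|\delta\psi|\le1_K(t)|h|/T$, the integral of this difference is $\simeq0$ by \eqref{eq:w} and \eqref{eq:m}. Moreover $J'(\delta\gamma)\delta\gamma'=(\partial_t+\partial_{t'})J(\delta\gamma)$, and $\nu$ is invariant under translation in $t$. Therefore
\[
\cL v[\psi\gamma']\simeq\cL\gamma[\psi\gamma']+\int\psi\,(\cR\gamma)'\cdot w .
\]
Next, $|\delta(\psi z)|\lesssim\om(|\delta w|+|h||w(x)|)$, so $\cL v[\psi z]\simeq\int\psi\,\cR\gamma\cdot z$ by \eqref{eq:w}.

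Differentiating $r=D\pi(\gamma)^T\cR\gamma$ gives
\[
r'\cdot w=(\cR\gamma)'\cdot D\pi(\gamma)w+\cR\gamma\cdot D^2\pi(\gamma)[\gamma',w].
\]
Here $D\pi(\gamma)w=w+O(|w|^2)$, and $D^2\pi(\gamma)[\gamma',w]=z+O(\om|w|^2)$ by the symmetry of $D^2\pi$. So the two terms linear in $w$ add up to
\[
\int\psi\big(r'\cdot w+O(\om^{p-1}|w|^2)\big)\simeq0,
\]
where we used \eqref{eq:res}, \eqref{eq:w} and \eqref{eq:m}. Now \eqref{eq:test} yields $\cL\gamma[\psi\gamma']\simeq0$.

\textbf{Step 3: the dilation identity.} We have $J(\delta\gamma)\cdot\delta\gamma'=\frac1p(\partial_t+\partial_{t'})|\delta\gamma|^p$. Integration by parts gives
\[
\cL\gamma[\psi\gamma']=\iint\Big(J(\delta\gamma)\cdot\gamma'(t)\int_{t'}^t\psi'(t_1)\,dt_1-\frac1p\psi'(t')|\delta\gamma|^p\Big)d\nu .
\]
Freeze $\gamma'$ at the argument of $\psi'$. We have $m(t+h)\le e^{|h|/(2L)}m(t)$. So the bound on $\gamma''$ in \eqref{eq:slope}, together with \eqref{eq:m}, gives
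\[
\cL\gamma[\psi\gamma']\simeq\frac{c_*}{p'}\int\psi'|\gamma'|^pdt\simeq\frac{c_*^{1-p'}}{p'}\big(|\Phi(a)|^{p'}-|\Phi(b)|^{p'}\big).
\]
The second step uses \eqref{eq:slope} and \eqref{eq:short}. Since $|\Phi|\approx\om^{p-1}$, the proposition follows.
\end{proof}

\section{The fractional $p$-Laplacian case}\label{sec:frac}
\begin{proposition}[Self-improvement]\label{prop:half}
Let $p>2$ and let $\ep=\ep(n,s,\N)$ be small. For $0\le\Lambda\le\Lambda_0$, $(H_\Lambda)$ implies $(H_{\Lambda/2})$.
\end{proposition}
\begin{proof}
Normalize a ball. We may assume $\lambda_0>0$. With $\om$ from \eqref{eq:omega}, it suffices to show $F(B_1)\le\tau_0\om^{p-1}$. We shall choose $\tau$, then $\theta$, then $\ep$. The symbol $o(1)$ refers to $\ep\to0$ with $\tau,\theta$ fixed, and is uniform in $\Lambda$ and in the ball. Take $P,v,\m$ from Proposition \ref{prop:trunc}, whose assertions we cite as (1)--(4).

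\textbf{Step 1: necks and junctions.} Remove from $[20T,\infty)$ all $t$ such that $|t+\log|x-x'||<20T$ for some distinct $x,x'\in P$. What remains is a union of consecutive closed intervals $[a_j,b_j]$, the last one unbounded. Their number is at most $c(\theta)$. Also $a_1\le c(\theta)T$ and $40T\le a_{j+1}-b_j\le c(\theta)T$.

For $t\in[a_j,b_j]$, the condition $|x-x'|<e^{-t}$ is an equivalence relation on $P$ that does not depend on $t$. Call its classes \emph{clusters of level $j$}. They have diameter at most $e^{-b_j-20T}$ and mutual distance at least $e^{-a_j+20T}$. Each splits into \emph{children} of level $j+1$. We keep only the clusters of level $1$ that meet $B_{5/4}$, and their descendants.

Choose a center $x_C$ in each cluster $C$, and let $\chi_{C,t}$ and $\Phi_C(t)$ be the corresponding objects of Section \ref{sec:neck}. The \emph{necks} $I_C=[a_j-10T,b_j+10T]$ around the points $x_C$ are pairwise disjoint, and $d\approx|x-x_C|$ on $I_C$. By (1) and (2), they satisfy (N1) and (N2) with $c_0$ independent of $\theta$.

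Let $C$ have level $j$ and children $C'$. The function $\chi_{C,b_j}-\sum\chi_{C',a_{j+1}}$ has increments $\lesssim\varrho$. Its support $U_C$ is covered by $c(\theta)T$ balls $B_{d(x)/4}(x)$. So \eqref{eq:LT}, (1) and (2) give
\begin{equation}\label{eq:junction}
\Big|\Phi_C(b_j)-\sum_{C'}\Phi_{C'}(a_{j+1})\Big|\le\om^{p-1}\big(c\,\m(U_C)+o(1)\big).
\end{equation}
No point lies in more than two of the sets $U_C$.

\textbf{Step 2: stopping.} Follow each chain of clusters, with $t$ increasing through the intervals $[a_j,b_j]$. Stop at the first $(C,t)$ with $|\Phi_C(t)|\le\tau\om^{p-1}$. For small $\theta$, Proposition \ref{prop:neck} applies before the stop. Its length bound shows that every chain stops. Adding its flux estimate and \eqref{eq:junction} over the part of the tree before the stops, we get
\begin{equation}\label{eq:tree}
\sum_{C\text{ of level }1}|\Phi_C(a_1)|\le\sum_{\text{stops}}|\Phi_C(t)|+\om^{p-1}\big(c_\tau\theta+o(1)\big).
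\end{equation}

To a stop associate the ball $B_*=B_{e^{-t+5T}}(x_C)$ and the number $\ell_*=\lambda(B_*)/\lambda_0$. These balls are disjoint, so $\sum\ell_*\le1$. Iterating \eqref{eq:D} from $B_*$ gives $M(B_{e^{-t+1}}(x_C))^{p-1}\le\om^{p-1}(c\ell_*^\beta+o(1))$. By (4), \eqref{eq:hold} and the stopping rule,
\[
\om^{1-p}|\Phi_C(t)|\le\min\{\tau,c\ell_*^\beta\}+c\,\m(B_*)+o(1).
\]
The minimum is at most $c\tau^{1-1/\beta}\ell_*$, and $1-1/\beta=1/(p-1)$. Thus \eqref{eq:tree} becomes
\begin{equation}\label{eq:top}
\sum_{C\text{ of level }1}|\Phi_C(a_1)|\le\om^{p-1}\big(c\tau^{\frac1{p-1}}+c_\tau\theta+o(1)\big).
\end{equation}

\textbf{Step 3: conclusion.} Let $\vp\in C_c^\infty(B_1)$ with $\|\vp\|_*\le1$. With sums over the clusters of level $1$, write
\[
\vp=\vp_1+\vp_2+\sum\vp(x_C)\chi_{C,a_1},\qquad\vp_1=\Big(1-\sum\chi_{C,a_1}\Big)\vp .
\]
We have $|\delta\vp_1|\lesssim\varrho+|\delta\vp|$, and $\lambda_v(\supp\vp_1)\le c(\theta)T\om^p$ by (1). So \eqref{eq:LT} and (2) give $|\cL v[\vp_1]|\le\om^{p-1}(c\theta^{1/p'}+o(1))$.

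Next, $\vp_2=\sum\chi_{C,a_1}(\vp-\vp(x_C))$ satisfies $\|\delta\vp_2\|_{L^p(\nu)}\le c(\theta)e^{-\kappa a_1/p'}$. Since $a_1\ge20T$ and $\lambda_v(B_2)\le1$, the term $\cL v[\vp_2]$ is negligible. Together with (3) and \eqref{eq:top},
\[
F(B_1)\le\om^{p-1}\big(c\tau^{\frac1{p-1}}+c_\tau\theta^{1/p'}+o(1)\big).
\]
The bracket is at most $\tau_0$ once $\tau$, $\theta$ and $\ep$ are chosen small, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Reduce to \eqref{eq:small}. If $p\le2$, Lemma \ref{lem:frame} gives $(H_0)$. If $p>2$, that lemma and Proposition \ref{prop:half} give $(H_{2^{-j}\Lambda_0})$ for all $j$, hence $(H_0)$ again. By \eqref{eq:D}, $M(B_r(x))\lesssim r^\alpha$ for $x\in B_{1/2}$ and $r\le\frac12$, where $32^{-\alpha}=\tau_2$. Now apply \eqref{eq:hold} and Campanato's theorem.
\end{proof}

\section{The $n$-Laplacian case}\label{sec:loc}
\begin{proof}[Proof of Theorem \ref{thm:2}]
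We run the same proof with $p=n$, $y=x$, $\delta g=\nabla g$ and $d\nu=dx$. Then \eqref{eq:J} holds for matrices. Also \eqref{eq:LT} holds with $2\cB_v=|\nabla v|^{n-2}\mathcal A(v)[\nabla v,\nabla v]$, where $\mathcal A$ is, up to sign, the second fundamental form. Now $(1-\Pi(v))\nabla v=0$, so the terms coming from the normal part of $\delta v$ disappear.

Put $q=n-\kappa$ and $q^*=q/(1-\kappa)>n$, and let
\[
\sigma=|\nabla u|^qdx,\qquad E(B)=(r^{-\kappa}\sigma(B))^{1/q},\qquad\|\vp\|_*=\|\nabla\vp\|_{L^{q^*}} .
\]
The H\"older exponent $\kappa/p'$ becomes $1-n/q^*$, also in the definition of $F$. In \eqref{eq:hold} the power of $\sigma(U)$ becomes $(n-1)/q$, and in Lemma \ref{lem:trace} the factor $M$ becomes $M^{q/n}$. Lemma \ref{lem:cacc} holds with $\ell$ in place of $\ell+|\delta v|$, by the product rule. Lemma \ref{lem:cap} is unchanged. The remaining changes are as follows.

\emph{Lemma \ref{lem:decay}.} By the stability of the Hodge decomposition \cite[Theorem 3]{IS}, there is $\vp\in W_0^{1,q^*}(B_4)$ with
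\[
\big\||\nabla v|^{-\kappa}\nabla v-\nabla\vp\big\|_{q^*}\lesssim\kappa\|\nabla v\|_q^{1-\kappa}.
\]
For small $\kappa$ this gives $\cL v[\vp]\ge\frac12\|\nabla v\|_q^q$ and $\|\vp\|_*+\|\eta\vp\|_*\lesssim\|\nabla v\|_q^{1-\kappa}$. The integrands of $\cL v[\vp]$ and $\cL u[\eta\vp]$ agree outside $U$, and $\int_U|\nabla v|^q\lesssim\sigma(U)$ by Poincar\'e's inequality. Hence $\sigma(B_1)\le c_1\sigma(U)+cF(B_4)^{q/(n-1)}$, and we conclude as before.

\emph{Lemma \ref{lem:frame}.} Let $\mathcal M$ be the maximal function of $1_{B_8}|\nabla u|$. Then $d_k+2^{-k}|\nabla u_k|\lesssim\min\{M,2^{-k}\mathcal M\}$. Therefore
\[
\Theta\lesssim\sum_k\min\{2^kM^2,2^{-k}\mathcal M^2\}\lesssim M\mathcal M,
\]
which gives \eqref{eq:Theta}. Dividing \eqref{eq:Qk} by $|x-y|$ and letting $y\to x$ gives $|\Pi(u_k)\nabla Q_k|\lesssim\Theta$ and $|\nabla Q_k|\lesssim\mathcal M$. By weak convergence, $Q\in W^{1,n}(B_2)$ and $|\Pi(u)\nabla Q|\lesssim\Theta$. The last paragraph of the proof then yields \eqref{eq:first}.

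\emph{Section \ref{sec:trunc}.} Take $\varrho=1/d$, $\cZ=Z\cap B_2$, and replace \eqref{eq:ubar} by $|\nabla\bar u|\lesssim\om/d$. The pointwise bound in (1) still refers to $v(x)-v(y)$. Estimate \eqref{eq:shell} follows directly from Lemma \ref{lem:cacc} and \eqref{eq:g}, so \eqref{eq:jump} is not needed. The rest is unchanged.

\emph{Section \ref{sec:neck}.} By conformal invariance we use the gradient and volume of $\R\times\mathbb S^{n-1}$. Thus $h$ stands for $\nabla t$, and $|h|=1$. Now $c_*=|\mathbb S^{n-1}|$ and $\cR\gamma=-(J(\gamma'))'$, and the curves of Lemma \ref{lem:formal} are geodesics. Inequality \eqref{eq:poinc} is the usual Poincar\'e inequality, because $A\ge\om$. In Step 4 of Lemma \ref{lem:excess}, $R=\eta'(w-\bar w)\otimes\nabla t$ and $Y=|w-\bar w|$. The dilation identity $\cL\gamma[\psi\gamma']=\frac{c_*}{p'}\int\psi'|\gamma'|^pdt$ is exact. All other lines hold as written.

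Section \ref{sec:frac} uses only these statements, and gives the theorem.
\end{proof}

\end{document}
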